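\documentclass[12pt]{article}

\usepackage{fullpage,amssymb,amsmath,amsthm,bm,hyperref}

\newcommand{\e}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Poisson statistics for binary quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Berry and Tabor conjectured that the values of a generic positive definite binary quadratic form at integer points, that is, the eigenvalues of a generic flat two-torus, are locally distributed like a Poisson process. We prove this with convergence in measure with respect to the form. In particular the gaps are exponentially distributed. The same holds for a fixed form with a generic linear term, and for quadratic polynomials modulo one. These results follow from a rigidity theorem for point processes that are invariant under quadratic shears.
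\end{abstract}

\section{Introduction}

For a positive definite form $Q(\bm m)=\alpha m_1^2+\beta m_1m_2+\gamma m_2^2$, let $\lambda_1\le\lambda_2\le\cdots$ be the numbers
\begin{equation}\label{eq:values}
\pi(4\alpha\gamma-\beta^2)^{-1/2}\,Q(\bm m),\qquad \bm m\in(\Z^2\setminus\{0\})/\pm .
\end{equation}
They are the Laplace eigenvalues of a flat torus, desymmetrized and scaled to have mean spacing one. Their Fourier transform is given by the theta sums $\sum f(\bm m/M)\e^{2\pi\mathrm{i}tQ(\bm m)}$. Marklof and Welsh \cite{MW} have bounded theta sums for almost all forms, and limit laws are established in \cite{GMO}. The central question about \eqref{eq:values} is the conjecture of Berry and Tabor \cite{BT} that, for generic $Q$, its local statistics are those of a Poisson process.

Sarnak \cite{Sa} proved that the pair correlation is Poissonian for almost every $Q$, and Eskin, Margulis and Mozes \cite{EMM} proved this under a Diophantine condition. Marklof \cite{Ma} used theta sums to treat the pair correlation of inhomogeneous forms, and three-dimensional boxes are treated in \cite{KMW}. Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} computed the triple correlation on average over $Q$, and deduced the existence of gaps exceeding $2.006$. For tori of high dimension, VanderKam \cite{Va} obtained the correlations up to an order depending on the dimension. The full Poisson law was obtained by Sinai \cite{Si} and Major \cite{Mj} when the ellipse is replaced by a random curve with infinitely many parameters.

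We say that a family of sequences is \emph{Poisson in measure} if, for $t$ uniform in $[0,T]$, the law of the random set $\{\lambda_j-t\}$ converges weakly as $T\to\infty$ to the Poisson process of intensity one, in measure on compact sets of parameters.

\begin{theorem}\label{thm:BT}
The sequences \eqref{eq:values} are Poisson in measure with respect to $(\alpha,\beta,\gamma)$. In particular, for every $s>0$,
\begin{equation}\label{eq:gaps}
\frac1N\#\{j\le N:\lambda_{j+1}-\lambda_j>s\}\to \e^{-s}
\end{equation}
in measure as $N\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:other}
The following are Poisson in measure, after scaling to mean spacing one.
\begin{enumerate}
\item The values $Q(\bm m-\bm y)$, $\bm m\in\Z^2$, for any fixed $Q$, with respect to $\bm y\in\R^2$.
\item The points $\alpha n^2+\beta n \bmod 1$, $n\le N$, with respect to $(\alpha,\beta)$. Here $T=N$.
\end{enumerate}
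\end{theorem}

For the second family see \cite{RS,RSZ,Ze}. Convergence in measure gives convergence almost everywhere along a subsequence. We do not prove almost everywhere convergence along all $T$, and we do not treat rectangles or the one-parameter family $\alpha n^2$.

Only first and second moments are computed in the proofs. Everything else comes from the following theorem. Let $\cU$ be the space of real polynomials of degree at most two, and $I$ a compact interval.

\begin{theorem}\label{thm:rigid}
Let $\Pi$ be a point process on $I\times\R$ with locally finite, absolutely continuous intensity. Suppose that its law is invariant and ergodic under the shears
\begin{equation}
(v,q)\mapsto(v,q+p(v)),\qquad p\in\cU,
\end{equation}
and that almost surely no two points have the same $v$. Then $\Pi$ is a Poisson process.
\end{theorem}

For polynomials of degree at most one this is essentially Davidson's conjecture on line processes \cite{Da}, which Kallenberg \cite{Ka} disproved using a random lattice. Related questions for affine invariant processes are raised in \cite{FM}.

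The paper is organized as follows. Section \ref{sec:planes} introduces marked versions of these processes. In section \ref{sec:group} we show that a counterexample to theorem \ref{thm:rigid} produces a process whose self-joinings near the diagonal form a Lie group, a local form of the simplicity property of \cite{dJR}. Section \ref{sec:drift} shows that two nearby configurations then differ by a polynomial map into this group. The idea of such a drift is Ratner's \cite{Ra}, and lemma \ref{lem:average} is a form of velocity averaging \cite{GLPS}. In section \ref{sec:dim} we deduce that the number of patterns grows polynomially, with an exponent akin to slow entropy \cite{KT}. Section \ref{sec:high} rules out symmetries that vanish to high order, using the commutator method of Bieberbach and Zassenhaus. In section \ref{sec:main} we prove a lower bound for the exponent that exceeds the upper bound, and then derive the applications.

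\section{Plane processes and profiles}\label{sec:planes}

A \emph{system} is a standard probability space $(\Omega,\PP)$ with an ergodic action of $\cU$. A \emph{plane process} over it consists of a space $Y=Z\times\R$, a \emph{direction} $v:Z\to I$, and an equivariant random countable set $\Pi\subset Y$ on which $v$ is injective. Here $p(z,q)=(z,q+p(v(z)))$. We require the intensity $m$ to be $\sigma$-finite and to give no mass to null sets of directions. We think of $(z,q)$ as the plane $\{p:q+p(v)=0\}$ in $\cU$, carrying a mark. The constant polynomial $t$ acts by the \emph{shift} $S^t$. We write $B_R$ for a ball of radius $R$ about the origin, and $\|\cdot\|$ for the norm of $L^2(Y,m)$.

Countably many plane processes over one system merge into one: mark each direction that occurs with the list of its planes. Functions on different plane processes can therefore be compared. Countably many extensions of a system have a common extension, namely an ergodic component of their relative product.

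\begin{lemma}\label{lem:product}
The second and third factorial moment measures of a plane process are $m^{\otimes2}$ and $m^{\otimes3}$.
\end{lemma}

\begin{proof}
This is the classical argument for line processes \cite{Da}. Take $A_1,A_2,A_3\subset Y$, each a product of a set of finite measure and a bounded interval, with directions in disjoint closed intervals. The integral of $\prod\#(p\Pi\cap A_i)$ over $p\in B_R$ is a sum over triples of planes, each contributing the volume of the intersection of $B_R$ with three transverse slabs. By the ergodic theorem for the shift, the measures $R^{-1}\sum_\Pi\delta_{(z,q/R)}$ converge. The limit is a $\cU$-invariant random variable, so it equals $m$. Hence the average over $B_R$ tends to $\prod m(A_i)$, and by ergodicity this is the expectation. Such sets suffice because directions are distinct. Pairs are treated in the same way.
\end{proof}

It follows that
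\begin{equation}
W(a)=\sum_{y\in\Pi}a(y)-\int a\,dm
\end{equation}
extends to an equivariant isometry $L^2(Y)\to L^2(\Omega)$. We also need a converse.

\begin{lemma}\label{lem:components}
If an invariant point process has intensity $m$ as above and second factorial moment at most $m^{\otimes2}$, then almost all of its ergodic components are plane processes of intensity $m$.
\end{lemma}

\begin{proof}
Directions are distinct, and $\sum_\Pi a$ has variance at most $\|a\|^2$. Apply this to the average of $a\circ S^t$ over a long interval, whose norm tends to zero.
\end{proof}

A \emph{profile} is a function $\rho:Y\to[0,1]$ on a plane process such that
\begin{equation}\label{eq:profile}
\int\rho(S^ty)\,dt\le1,\qquad \int_{v\in A}\rho\,dm\le|A|\quad(A\subset I).
\end{equation}
Profiles span a dense subspace of $L^2(Y)$. The \emph{shape} $t\mapsto\rho(S^ty)$ lies in a weak-$*$ compact set $\mathcal R$. The \emph{law} of a $k$-tuple of profiles is the law of the point process of directions and shapes in the locally compact space $I\times(\mathcal R^k\setminus0)$. A \emph{copy} is a tuple with the same law.

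\begin{lemma}\label{lem:compact}
Every sequence of $k$-tuples of profiles has a subsequence whose laws and intensities converge. Almost every ergodic component of the limit is the law of a tuple of profiles with the limiting intensity. If the norms of the entries converge to those of the limit, then so do their mutual distances.
\end{lemma}

\begin{proof}
By \eqref{eq:profile} and lemma \ref{lem:product}, three moments are uniformly bounded on compact sets. Now use lemma \ref{lem:components}. Inner products are continuous in the intensity once one factor has been smoothed along the shift. Convergence of the norms makes the error of such a smoothing uniformly small.
\end{proof}

\section{The groups $\cG$ and $G$}\label{sec:group}

From now until section \ref{sec:apps} we assume that theorem \ref{thm:rigid} is false.

\subsection{Rigid profiles}

A nonzero profile is \emph{rigid} if there is $\epsilon>0$ such that, in any system, every sequence of copies within distance $\epsilon$ of one copy has a convergent subsequence.

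\begin{proposition}\label{prop:exists}
There is a rigid profile.
\end{proposition}

\begin{proof}
For $f\in C_c(I\times\R)$ with $0\le f\le\frac12$, put $f_\rho(y)=\int f(v,t)\rho(S^{-t}y)\,dt$ and
\begin{equation}
\Phi(\rho)=\exp\Big(\int f_\rho\,dm\Big)\,\E\prod_{y\in\Pi}(1-f_\rho(y)).
\end{equation}
If $\Phi(\rho)=1$ for all $f$ and all profiles on our counterexample, then scaling and polarization show that all its factorial moments are Poissonian. So for some $f$, some sign and some $c>0$, the functional
\begin{equation}
\mathcal E(\rho)=\pm(\Phi(\rho)-1)-c\int(\rho+\rho^2)\,dm
\end{equation}
has positive supremum over all profiles in all systems. The last integral is lower semicontinuous in the law. The functional $\Phi$ is continuous, since by lemma \ref{lem:product} the planes with $f_\rho<\tau$ contribute a factor tending to $1$ in probability as $\tau\to0$. By lemma \ref{lem:compact} there is a maximizer $\rho\ne0$.

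The derivative of $\Phi$ in a direction $h$ is $O(\|h\|)$, because
\begin{equation}\label{eq:derivative}
\sum_\Pi\frac{f_h}{1-f_\rho}-\int f_h\,dm=W\Big(\frac{f_h}{1-f_\rho}\Big)+\int\frac{f_hf_\rho}{1-f_\rho}\,dm.
\end{equation}
Decreasing $\rho$ slightly on $\{\rho>\tau\}$ gives $c\,m(\rho>\tau)\ll m(\rho>\tau)^{1/2}$. Thus the support of $\rho$ has finite measure.

Let $\rho_n$ be copies within $\epsilon$ of one copy. Pass to a subsequence for which $\rho_n\to\bar\rho$ weakly, $\|\rho_n-\bar\rho\|\to\delta\le2\epsilon$, and $\int(\rho_n-\bar\rho)\,dm\to e\ge0$. Then $\bar\rho$ is a profile. Put $b_n=f_{\rho_n}-f_{\bar\rho}$. The bound on supports gives $\limsup\|b_n\|_1\ll\delta$, and we may assume $\int b_n\,dm\to\beta$ with $0\le\beta\ll e$. With $P=\prod(1-f_{\bar\rho})$ and $\tilde b_n=b_n/(1-f_{\bar\rho})$, Taylor's formula and lemma \ref{lem:product} give
\begin{equation}
\E\prod(1-f_{\rho_n})=\E P\Big(1-\sum\tilde b_n(y)+\tfrac12\sum_{y\ne y'}\tilde b_n(y)\tilde b_n(y')\Big)+O(\|b_n\|_1^3).
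\end{equation}
The linear term tends to $-\beta\,\E P$ by \eqref{eq:derivative}. The quadratic term is given by a bounded kernel. Its part on $A\times A$ tends to zero if $m(A)<\infty$, and as $A$ increases to $Y$ the rest is $O(\beta\delta)$. Hence
\[
0\le\lim\big(\mathcal E(\rho_n)-\mathcal E(\bar\rho)\big)\le O(e\delta+\delta^3)-c(e+\delta^2).
\]
For small $\epsilon$ this forces $\delta=0$.
\end{proof}

\subsection{Models}

We say that $\sigma$ is \emph{bounded over} $\rho$ if, for any copies $(\rho',\sigma_n)$ of $(\rho,\sigma)$ in one system, the sequence $\sigma_n$ has a convergent subsequence. By taking common extensions, the size of a $\delta$-separated family of such $\sigma_n$ is then bounded. Lemma \ref{lem:compact} gives the following stable form.

\begin{lemma}\label{lem:stable}
Let $\sigma$ be bounded over $\rho$. For each $\delta>0$ there is $J$ with the following property. If the pairs $(\rho_i,\sigma_i)$, $i\le J$, have laws and norms close enough to those of $(\rho,\sigma)$, and the $\rho_i$ are close enough to each other, then two of the $\sigma_i$ are within $\delta$.
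\end{lemma}

In particular boundedness is transitive. Fix a rigid $\rho$. There is a system $\Omega_\rho$, generated by countably many profiles bounded over $\rho$, whose extensions contain no further such profiles. Otherwise transfinite induction would give uncountably many $\delta$-separated ones. Laws and norms lie in a separable metric space, so those of one pair would be a limit of those of others, contrary to lemma \ref{lem:stable}.

Every profile $\sigma$ over $\Omega_\rho$ is bounded over $\rho$, since $W(\sigma)$ is approximated by continuous functions of finitely many generators. Let $Y_\rho$ be a plane process carrying all these profiles. The group $\cG$ of automorphisms of the system $\Omega_\rho$ acts on $Y_\rho$, preserving $m$ and $v$. We write $\pi(g)a=a\circ g^{-1}$.

\begin{lemma}\label{lem:graph}
Let $\sigma$ be a rigid profile on $Y_\rho$ over which $\rho$ is bounded. For some $\epsilon>0$, every ergodic self-joining of $\Omega_\rho$ in which the two copies of $\sigma$ are within $\epsilon$ is the graph of an element of $\cG$. These elements form a compact set.
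\end{lemma}

\begin{proof}
By rigidity the two copies of $\sigma$ are bounded over each other. By transitivity and maximality, the two copies of $\Omega_\rho$ carry the same profiles, so the joining is a graph. For a sequence $g_n$ of such elements and any profile $\sigma'$, rigidity and lemma \ref{lem:stable} show that $\pi(g_n)^{\pm1}\sigma'$ have convergent subsequences.
\end{proof}

Taking $\sigma=\rho$, we see that $\cG$ is locally compact. For a self-joining $\lambda$ define a contraction $U_\lambda$ of $L^2(Y)$ by
\begin{equation}\label{eq:U}
\langle U_\lambda a,b\rangle=\int W(a)(\omega)\overline{W(b)(\omega')}\,d\lambda=\E_\lambda\sum_{v(y)=v(y')}a(y)\overline{b(y')}.
\end{equation}
A \emph{model} is a plane process over its own configuration space, together with a connected Lie group $G$ that acts faithfully on $Y$, preserves $v$ and the law of $\Pi$, contains $\cU$ in its centre, and satisfies the following condition.

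\begin{enumerate}
\item[(R)] There is a finite tuple $\bm f$ in $L^2(Y)$ such that every ergodic self-joining with $\|U_\lambda\bm f-\bm f\|$ small is the graph of some $g\in G$, and $g\to1$ as this norm tends to zero.
\end{enumerate}

By the Gleason--Yamabe theorem \cite{MZ}, $\cG$ has an open subgroup $\cG'$ with a compact normal subgroup $K$, as small as we please, such that $\cG'/K$ is a connected Lie group. More generally, let $K$ be any compact normal subgroup with this property. Let $Y$ be the part of $Y_\rho/K$ over some set of directions, and let $G$ be the image of $\cG'$.

We claim that this is a model whenever $Y$ carries a profile satisfying the conclusion of lemma \ref{lem:graph}. Indeed, self-joinings lift to $\Omega_\rho$. By compactness, an element of $\cG$ that nearly fixes enough vectors of $L^2(Y)$ acts on $L^2(Y)$ like an element near the identity. A single finite tuple suffices because $G$ has no small subgroups. In particular $Y_\rho/K$ is a model for small $K$, since it carries the $K$-average of $\rho$.

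We realize $Y$ as a locally compact space with a continuous action and Radon intensity, using the spectrum of a separable invariant algebra of smoothed functions. We enlarge this algebra when further equivariant maps are required to be continuous.

\section{Nearby configurations}\label{sec:drift}

Let $\cV=\cU\oplus\cW$ act on a plane process. Outside section \ref{sec:high} we have $\cW=0$. In that section $\cW$ is an abelian subalgebra of the Lie algebra $\fg$ of a model, and we identify it with its exponential. Decompose $L^2(Y)$ over the frequencies $\theta\in\cV^*$. Consider dilations
\begin{equation}
D_n(p,x)=(L_np,R_nx),\qquad D_n'(p,x)=(L_np,R_nT_nx),
\end{equation}
with $L_n,R_n\to\infty$ and $T_n\to1$. We assume that there are subspaces $N_\theta\subset\cV$ with two properties.

\begin{enumerate}
\item[(H1)] Each nonzero $\tau\in\cV^*$ annihilates $N_\theta$ only for a null set of $\theta$.
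\item[(H2)] For each $\delta>0$ the spectrum is exhausted by disjoint compact sets $E$ such that, for large $n$, all $\tau\in D_n^*E-D_n'^*E$ satisfy $|\tau(\eta)|\le\delta(1+|\tau|)|\eta|$ for $\eta\in N_\theta$, $\theta\in E$.
\end{enumerate}

For $\cW=0$ we write $R_n$ for $L_n$. The spectrum then lies on the cone of multiples of evaluations $p\mapsto p(v)$. Both properties hold for the line $N_\theta$ spanned by $(\,\cdot-v)^2$, which is normal to the cone.

A sequence $\omega_n$ is \emph{generic} for $D_n$ if $\xi\mapsto F(D_n\xi\cdot\omega_n)$ tends to $\E F$ as a tempered distribution, for each $F$ in a countable family of integrable functions. We enlarge the family as needed. When $\cW=0$, the ergodic theorem and Egorov's theorem give sets of measure close to one in which every sequence is generic.

Let $\omega_n,\omega_n'$ be generic for $D_n,D_n'$. Along a subsequence, the image of Lebesgue measure under $\xi\mapsto(\xi,D_n\xi\cdot\omega_n,D_n'\xi\cdot\omega_n')$ converges to $d\xi\,\lambda_\xi$, where $\lambda_\xi$ is a $\cV$-invariant self-joining. Its operator $U_\xi$ commutes with $\cV$, and so has components $U_\xi(\theta)$.

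\subsection{Polynomial drift}

\begin{lemma}\label{lem:average}
\begin{enumerate}
\item For almost every $\xi$, almost every $\cV$-ergodic component of $\lambda_\xi$ has operator $U_\xi$.
\item For fixed $a,b$, the function $\langle U_\xi a,b\rangle$ lies in a compact subset of $L^1_{\rm loc}$ that does not depend on the sequences.
\item For almost every $\theta$, the function $U_\xi(\theta)$ is constant along $N_\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function
\[
u_n(\xi)=W(a)(D_n\xi\cdot\omega_n)\overline{W(b)(D_n'\xi\cdot\omega_n')}
\]
tends weakly to $\langle U_\xi a,b\rangle$. If $a$ and $b$ have spectrum in $E$, its Fourier transform is supported in the set described in (H2). Letting $\delta\to0$ proves the third part.

Now approximate $a$ and $b$ by finite sums of pieces $a_E,b_E$, and put $c_E=\|a_E\|\|b_E\|$. Let $u_n^\ell$ be the average of $u_n$ at distance $\ell$ in the undilated variables, using a nonnegative kernel with compactly supported Fourier transform. For large $\ell$ the terms with $E\ne E'$ vanish. By Cauchy--Schwarz and the ergodic theorem for $|W(a_E)|^2$ and $|W(b_E)|^2$, the term belonging to $E$ is bounded by $2c_E$, up to an error that is small in $L^1$ as $n\to\infty$ and then $\ell\to\infty$.

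Multiply by a Schwartz function $\chi$ with Fourier support in $B_1$, and retain the frequencies $|\tau|\gg1/\delta$. The term belonging to $E$ is then fixed by a smooth homogeneous multiplier, supported where $|\tau(\eta)|\ll\delta|\tau||\eta|$ for $\eta\in N_\theta$, $\theta\in E$. This multiplier has weak type $(1,1)$, so the errors stay small in measure. By Plancherel's theorem the bounded parts have a sum of squared norm
\[
\ll\Big(\sum_Ec_E\Big)\sup_\tau\sum_{E\,:\,\tau\text{ lies in the support}}c_E .
\]
This tends to zero with $\delta$, by (H1) and compactness of the sphere. Thus $\chi u_n^\ell$ is close in measure to its low frequency part, which converges. This gives the second part. It also shows that the ergodic averages of $W(a)\otimes\overline{W(b)}$ are $\lambda_\xi$-almost surely constant, which is the first part.
\end{proof}

Suppose now that we have a model, and that (R) also holds for $\cV$-ergodic joinings. Let $\fz\subset\fg$ be the centralizer of $\cV$, and let $\fk_\theta\subset\fz$ be the kernel of its representation $\pi_\theta$ at frequency $\theta$. Put $\Delta(\xi)^2=\int|W(\bm f)(\omega)-W(\bm f)(\omega')|^2d\lambda_\xi$.

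\begin{proposition}\label{prop:drift}
If $\int_{B_1}\Delta^2$ is below a fixed positive constant, then $U_\xi=\pi(\exp\zeta(\xi))$ for almost all $\xi\in\cV$. Here $\zeta:\cV\to\fz$ is a polynomial of bounded degree with
\begin{equation}\label{eq:transport}
\partial_\eta\zeta\in\fk_\theta\qquad(\eta\in N_\theta,\ \text{almost all }\theta).
\end{equation}
It tends to zero with the integral.
\end{proposition}

\begin{proof}
We first show that $\Delta$ is uniformly small on $B_{1/2}$. Write $\Delta(\xi)^2$ as the integral of a bounded function $\Delta(\xi,\theta)^2$ against the spectral measure of $\bm f$. This function is constant along $N_\theta$. By (R) and continuity of each $\pi_\theta$, outside a fixed small set of $\theta$ the value $\Delta(\xi,\theta)$ is small whenever $\Delta(\xi)$ is small enough. Hence for each $\epsilon$ there are $\epsilon',\kappa>0$ with the following property. If $\Delta(\xi)\ge\epsilon$, then $\Delta\ge\epsilon'$ almost everywhere on $\xi+N_\theta$, for a set of $\theta$ of measure at least $\kappa$.

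Start a random walk at such a point $\xi\in B_{1/2}$. At each step choose $\theta$ at random and move uniformly in a small ball of $N_\theta$. By (H1), the law after $\dim\cV$ steps is absolutely continuous. With probability bounded below, $\Delta$ is bounded below at the endpoint. This is impossible if $\int_{B_1}\Delta^2$ is small.

So $U_\xi=\pi(\exp\zeta(\xi))$ on $B_{1/2}$, with $\zeta$ uniformly small. For all $\theta$ outside a small set, $\exp$ is injective on this range modulo the kernel of $\pi_\theta$. For these $\theta$, \eqref{eq:transport} holds in the sense of distributions. If the excluded set is small enough, no nonzero element lies in almost all of the remaining $\fk_\theta$. By (H1), this constant coefficient system has no nonzero complex characteristic. By the Nullstellensatz its solutions are polynomials of bounded degree. Differentiation now gives \eqref{eq:transport} for almost all $\theta$.

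Suppose the formula holds on $B_r$. The operators $U_\xi'=\pi(\exp\zeta(\xi))^{-1}U_\xi$ again come from $\cV$-ergodic joinings. They are constant along $N_\theta$, since $\fk_\theta$ is an ideal. If $|\xi|$ is only slightly larger than $r$, then by (H1) the space $\xi+N_\theta$ meets $B_r$ for nearly all $\theta$. So $U_\xi'\bm f$ is close to $\bm f$ on a larger ball. There $U_\xi'$ is the exponential of a polynomial, which vanishes on $B_r$ and hence identically. Thus no finite $r$ is maximal.
\end{proof}

\subsection{Matching the planes}

Given a measure on a real algebraic variety, almost every point lies on an irreducible subvariety carrying a part of the measure that gives no mass to proper subvarieties. We call this the \emph{variety of the point}. Almost every point is smooth on its variety.

Let $\cA=\cU$ if $\cW=0$, and $\cA=\cW$ otherwise. Let $M_y\subset\cA$ be the Lie algebra of the stabilizer of $y$. Tangent vectors to the variety of $M_y$ in the Grassmannian are linear maps $w:M_y\to\cA/M_y$. For $\cA=\cU$ we have $M_y=\{p:p(v)=0\}$, and $wp$ is a multiple of the shift by $p'(v)$.

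Consider pairs of planes $y\in D_n\xi\cdot\omega_n$, $y'\in D_n'\xi\cdot\omega_n'$ whose directions differ by at most $\delta_n$, where $\delta_n\to0$ slowly. Attach to each pair the vector $w$, equal to $R_n$ times the displacement from $T_n^{-1}M_{y'}$ to $M_y$.

\begin{lemma}\label{lem:match}
Suppose that $\cW=0$, or that $U_\xi=\pi(g_\xi)$. Along a subsequence, the tuples $(\xi,y,y',w)$ have a limiting distribution whose $(y,y')$-marginal is given by $U_\xi$ as in \eqref{eq:U}. In the limit $w$ is finite and tangent, and the distribution is invariant under
\begin{equation}\label{eq:slide}
(\xi,y,y',w)\mapsto(\xi+\eta,y,\exp(w\eta)y',w),\qquad\eta\in M_y.
\end{equation}
\end{lemma}

\begin{proof}
Make $M_y$ and its variety continuous functions of $y$. In the limit $M_y=M_{y'}$, so before the limit these are nearby smooth points of one variety. (The maps $T_n$ will preserve these varieties.) For each pair of planes, translation along $M_y$ preserves Lebesgue measure, fixes $y$ and moves $y'$. This gives \eqref{eq:slide} where $w$ stays finite.

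Where $|w|\to\infty$, translate by $\eta/|w|$ instead. That part of the limit is invariant under a nontrivial flow of $y'$ alone. This is impossible if $y'=g_\xi y$. It is also impossible if the flow is the shift, since the $y$-marginal is at most $m$.
\end{proof}

Let $\fg_y\subset\fg$ be the Lie algebra of the stabilizer of $y$. A linear map $A:\cA\to\fz$ is \emph{tangential} if, for almost every $y$, there is a tangent vector $w$ with $A\eta-w\eta\in\fg_y$ for all $\eta\in M_y$. A bilinear map is tangential if it is so in each variable and maps $M_y\times M_y$ into $\fg_y$. These notions are invariant under the adjoint action of $\fz$.

For the polynomial of proposition \ref{prop:drift}, lemma \ref{lem:match} gives
\[
\exp\zeta(\xi+\eta)\,y=\exp(w\eta)\exp\zeta(\xi)\,y,\qquad\eta\in M_y.
\]
On a level set of $M_y$, the elements of $\fz$ that move each plane as some element of $\cA$ does form an ideal, which is abelian modulo the kernel of the action. So $\zeta(\xi+\eta)$ is affine in $\eta\in M_y$ modulo that kernel, and the first and second derivatives of $\zeta$ along $\cA$ are tangential.

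Let $\ft$ be the space of polynomials that have this property and satisfy \eqref{eq:transport}. Under the pointwise bracket it is a finite-dimensional Lie algebra, graded by degree: $\ft=\bigoplus\ft_j$.

\section{Dimension}\label{sec:dim}

For a tuple $\bm\rho$ of profiles, define its \emph{pattern} at scale $R$ by
\begin{equation}
X_R(\bm\rho)(p,u)=R\sum_{y\in p\Pi,\ 0\le v(y)-u\le1/R}\bm\rho(y),\qquad p\in B_R,\ u\in\R.
\end{equation}
We use the $L^1$ distance, averaged in $p$ and integrated in $u$. Let $\cN(\bm\rho,R,\eta)$ be the least number of $\eta$-balls that contain the pattern with probability at least $1-\eta$, and put
\begin{equation}
\dim\bm\rho=\sup_{\eta>0}\limsup_{R\to\infty}\frac{\log\cN(\bm\rho,R,\eta)}{\log R}.
\end{equation}

Two generic sequences have close patterns if and only if the fields $W(\bm\rho)$ are close in mean square on $B_R$. One implication follows by integrating in $u$. For the other, use lemma \ref{lem:match}. If the fields are close, then $\bm\rho(y)$ is close to $\bm\rho(y')$ on average, both before and after the motion \eqref{eq:slide}. As shapes are integrable, $w=R(v'-v)$ must then be small for most pairs.

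\begin{proposition}\label{prop:upper}
Every tuple $\bm\rho$ of profiles on a model satisfies
\begin{equation}\label{eq:upper}
\dim\bm\rho\le\Lambda:=\sum_jj\dim\ft_j,
\end{equation}
where $\ft$ is formed with $\cW=0$.
\end{proposition}

\begin{proof}
Work in a set in which every sequence is generic, and let $d_R$ be the mean square distance of the fields $W(\bm f)$ on $B_R$. Fix a small $\eta_0$. We claim that, for each $H$ and all large $R$, a subset of $d_R$-diameter $\eta_0$ has $O(H^\Lambda)$ points that are $\eta_0/2$-separated for $d_{HR}$. The implied constant does not depend on $H$.

Given $J$ such points along a sequence of scales, compare each with the first. Proposition \ref{prop:drift} gives $J$ elements of a fixed compact subset of the simply connected group with Lie algebra $\ft$. The substitution $\xi\mapsto\xi/H$ is an automorphism of this group which multiplies Haar measure by $H^{-\Lambda}$. By separation, the $J$ translates of the image of a small fixed neighbourhood are disjoint. This proves the claim.

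Iteration gives a cover by $R^{\Lambda+O(1/\log H)}$ sets of $d_R$-diameter $\eta_0$. The same compactness argument divides each into boundedly many sets on which the pattern of $\bm\rho$ varies by at most $\eta$.
\end{proof}

\begin{lemma}\label{lem:dim}
\begin{enumerate}
\item If $\sigma$ is bounded over $\rho$, then $\dim(\rho,\sigma)=\dim\rho$.
\item If it is not, then $\dim(\rho,\sigma)\ge\dim\rho+\frac13$.
\item A nonzero profile of finite dimension is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, suppose that arbitrarily many generic sequences are very close for $\rho$ but $2\delta$-separated for $\sigma$, in mean square. Take $J$ from lemma \ref{lem:stable}. By lemma \ref{lem:average} and Ramsey's theorem, we can choose $J$ sequences for which the local distances between the copies of $\sigma$ are nearly the same function of $\xi$ for all pairs. For most $\xi$, lemma \ref{lem:stable} says that one of these distances is at most $\delta$. Then all are nearly that small, a contradiction. So a small ball for $\rho$ splits into boundedly many small balls for $(\rho,\sigma)$.

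For the other parts we use that two profiles at distance at least $\delta$ have patterns at distance at least $\delta^2/2$, except with probability $O_\delta(1/R)$. To see this, let $V$ be their difference and let $\tau$ be small in terms of $\delta$. The distance between the patterns is at least the average over $B_R$ of $\sum_{|V(y)|\ge\tau}|V(y)|$, less the contribution of other planes with direction within $1/R$. By lemma \ref{lem:product} the first term has mean at least $\delta^2-2\tau$ and variance $O(1/R)$. The second has mean $O_\tau(1/R)$.

Now let $\bm\rho_1,\bm\rho_2,\dots$ be $\delta$-separated copies of $\bm\rho$ whose first entries are within $\epsilon$ of a copy of the first entry $\rho$. Fix $\eta_0$, take $\epsilon$ small in terms of $\eta_0$, take $\eta$ small in terms of $\eta_0$ and $\delta$, and put $J=\lfloor R^{1/3}\rfloor$. Fix an optimal $\eta$-cover for $\bm\rho$. With probability at least $1-\eta_0$, the first $J$ patterns are pairwise separated, and at least half of them are covered and have first entry within $\eta_0/4$ of $X_R(\rho)$. Each such value of $X_R(\rho)$ thus accounts for $J/2$ centres, and values more than $\eta_0$ apart account for different centres. Hence
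\[
\cN(\rho,R,\eta_0)\le2J^{-1}\cN(\bm\rho,R,\eta).
\]
The second part is the case $\epsilon=0$. For the third, take $\bm\rho=\rho$ and choose $\eta_0$ at which the exponent exceeds $\dim\rho-\frac13$.
\end{proof}

Let $\nu_y$ be the reduced Palm law at $y$, that is, the law of the other planes given that $y\in\Pi$.

\begin{proposition}\label{prop:minimal}
There is a model with the following properties.
\begin{enumerate}
\item If $a\ne0$ and $\pi(g_n)a\to a$, then $g_n$ is bounded in $G$.
\item Compact normal subgroups of $G$ are finite, and $\fg$ acts faithfully over every set of directions of positive intensity.
\item Almost every $\nu_y$ is ergodic under $\{p\in\cU:p(v(y))=0\}$.
\item The pairs $(v(y),\nu_y)$ with $\nu_y\ne\PP$ form a nonempty plane process $\bar Y$, on which $\fg$ acts faithfully.
\end{enumerate}
\end{proposition}

\begin{proof}
By propositions \ref{prop:exists} and \ref{prop:upper}, some nonzero profile has finite dimension. Choose $\rho\ne0$ whose dimension is less than the infimum plus $\frac13$. By lemma \ref{lem:dim} it is rigid, and every nonzero profile $\sigma$ on $Y_\rho$ satisfies
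\[
\dim\sigma\le\dim(\rho,\sigma)=\dim\rho<\dim\sigma+\tfrac13 .
\]
So lemma \ref{lem:graph} applies to every such $\sigma$, and each of the processes described after (R) is a model. Choose one with $\dim G$ minimal.

The first property follows from lemma \ref{lem:graph}, applied to a profile obtained by truncating and scaling the indicator of $\{|a|>\tau\}$. The second follows from minimality. The ergodic component of the surroundings of a plane is a $K$-invariant mark of that plane. It is a function of $y$ because $Y_\rho$ carries all profiles, and this gives the third.

The process is not Poisson, since otherwise we could resample a small set of directions and contradict rigidity. By Mecke's theorem \cite{Me}, $\nu_y\ne\PP$ on a set of positive measure. For $F=\prod(1-f)$, the computation \eqref{eq:derivative} shows that $\nu_y(F)-\E F$ lies in $L^2(Y)$. So $\bar Y$ is a plane process. The kernel of the action on it is compact and normal, hence finite.
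\end{proof}

We fix this model for the rest of the proof.

\section{Symmetries of high order}\label{sec:high}

\subsection{Curves}

For a direction $v$, let $\fk_v\subset\fk_v'$ be the ideals of $\fg$ that act on the planes of direction $v$ trivially and by shifts, respectively. The speed of the shift may depend on the mark. A \emph{curve} is a polynomial map $c:\R\to\fg$. It has \emph{order} $r$ if, for almost every direction $v$ that occurs,
\begin{equation}\label{eq:order}
c(v),c'(v),\dots,c^{(r-2)}(v)\in\fk_v,\qquad c^{(r-1)}(v)\in\fk_v'.
\end{equation}
For example $p_u=(\,\cdot-u)^2\in\cU$ has order $3$. Orders of nonzero curves are bounded, since the derivatives of order less than $\dim\fg$ at a generic point span all the values.

The aim of this section is the following.

\begin{proposition}\label{prop:high}
No nonzero curve has order $r\ge4$ and degree at most $2r-4$.
\end{proposition}

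Let $b$ be a curve of order $r$ whose values span an abelian algebra $\cA$ which moves almost every plane. Then $b^{(i)}(v)\in M_y$ for $i\le r-2$, and $v$ is an algebraic function of $M_y$. A tangent vector therefore sends $b^{(i)}(v)$ to a multiple of $b^{(i+1)}(v)$. So $A\circ b$ has order $r-1$ for every tangential $A$.

\begin{lemma}\label{lem:double}
Suppose that $r\ge3$, $\deg b\le2r-4$, and $\mathsf B\ne0$ is a tangential bilinear map on $\cA$. If $r=3$, assume that $\mathsf B$ is symmetric. Then there is a nonzero curve of order $r'>r$ and degree at most $2r'-4$.
\end{lemma}

\begin{proof}
Modulo $\fk_v$ we have
\begin{equation}\label{eq:factor}
\mathsf B(b(u),b(u'))\equiv(u-v)^{r-2}(u'-v)^{r-2}C(u,u'),
\end{equation}
where $C(v,u')$ and $C(u,v)$ lie in $\fk_v'$ and $C(v,v)\equiv0$. If the left side is nonzero on $u=u'$, its restriction has order $2r-2$ and degree at most $4r-8$. Otherwise divide by the highest power of $u-u'$ before restricting. The result has order $2r-3$ and degree at most $4r-10$, which suffices for $r\ge4$. In the symmetric case with $r=3$ the result would be a constant lying in almost every $\fk_v$, which is impossible.
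\end{proof}

Suppose that proposition \ref{prop:high} fails. Fix a counterexample $b$ with $r$ maximal, and let $\cW_0$ be the span of its values. The bracket $[b(u),b(u')]$ satisfies \eqref{eq:factor}, so $\cW_0$ is abelian.

Each composition factor of the adjoint representation occurs in $\fg/\fk_v$ for a set of $v$ of positive measure. The corresponding $b(v)$ act trivially on it, and they span $\cW_0$. Thus $\operatorname{ad}\cW_0$ is nilpotent.

For any abelian $\cW$ with $\operatorname{ad}\cW$ nilpotent, a torus in the closure of $\exp\cW$ is central, hence trivial. So $\cW$ is a closed vector subgroup of $G$. By proposition \ref{prop:minimal}, each $a\ne0$ then satisfies
\begin{equation}\label{eq:proper}
\inf_{x\in\cW,\ |x|\ge1}\|\pi(x)a-a\|>0.
\end{equation}
In particular $\cW_0$ has no invariant vector and moves almost every plane.

\subsection{A maximal abelian algebra}

Let $\cW\supset\cW_0$ be abelian, with centralizer $\fz$. For a frequency $s\in\cW^*$ of $L^2(Y)$, let $N_s\subset\cW$ be the conormal space of the variety of $s$, and let $\fk_s\subset\fz$ be the kernel at $s$.

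A linear or bilinear map on $\cW$ with values in $\fz$ is \emph{admissible} if it is tangential for both $Y$ and $\bar Y$, and sends $N_s$ to $\fk_s$ in each variable, for almost all $s$. A bilinear map on $\cU\times\cW$ is admissible if it is so in the second variable and takes values in $\fk_v$ when the first variable vanishes at $v$.

\begin{lemma}\label{lem:tower}
There is an abelian $\cW\supset\cW_0$ such that
\begin{enumerate}
\item $\operatorname{ad}\cW$ is nilpotent;
\item the $N_s$, over any set of positive measure, span $\cW$;
\item $M_y+N_s=\cW$ for almost all $y\in\bar Y$ and $s$;
\item admissible bilinear maps on $\cW\times\cW$ and on $\cU\times\cW$ vanish;
\item admissible linear maps take values in $\cW$.
\end{enumerate}
\end{lemma}

\begin{proof}
We check the first four properties for $\cW_0$. The nonzero polynomial $s(b(u))$ vanishes to order $r-1$ at $v$. So $v$ is an algebraic function of $s$, and $b^{(i)}(v)\in N_s$ for $i\le r-3$. This gives the second property. The third follows by Hermite interpolation, as $(r-1)+(r-2)>\deg b$. For the fourth use lemma \ref{lem:double} and maximality of $r$. In the mixed case, the same division applied to $\mathsf B(p_u,b(u'))$ gives order $r+1$ and degree at most $2r-2$.

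Take $\cW$ maximal with the first four properties. Let $A$ be admissible, and put $\cW'=\cW+A\cW$. It suffices to show that $\cW'$ has these properties too. The map $[Ax,Ax']$ is admissible, so $\cW'$ is abelian. The argument with composition factors, using $AN_s\subset\fk_s$ and the second property, shows that $A\cW$ acts nilpotently on $\fz$. Every generalized eigenspace of $\operatorname{ad}Ax$ on $\fg_{\mathbb C}$ meets $\fz_{\mathbb C}$, so the first property holds.

We mark the objects belonging to $\cW'$ with a prime. If a polynomial $P$ vanishes on the variety of $s$, then $P(s)$ and $s'(A\,dP_s)$ vanish on that of $s'$. Differentiating, and using that $A$ is tangential, we get
\begin{equation}\label{eq:inclusions}
N_s\subset N'_{s'},\quad AN_s\subset N'_{s'}+\cW,\qquad M_y=M_y'\cap\cW,\quad AM_y\subset M_y'+\cW.
\end{equation}
These give the second and third properties.

Let $A'$ be an admissible linear map on $\cW'$. By \eqref{eq:inclusions} its restriction to $\cW$ is admissible. We claim that $A'A$ is admissible if this restriction vanishes. The condition on $N_s$ follows from \eqref{eq:inclusions}. At a generic point $M'$ of the variety of $M_y'$, there is a unique tangent vector $w$ at $M=M'\cap\cW$ with $(A-w)M\subset M'$. Differentiate this relation along the tangent vector of $A'$, which fixes $M$. We find that $A'A\eta=A'(A-w)\eta$ moves $y$ as $-\dot w\eta$ does, and $\dot w$ is tangent at $M$. This proves the claim.

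Apply these two statements to an admissible bilinear map, one variable at a time. The condition on $M_y\times M_y$ is inherited at each step by \eqref{eq:inclusions}. The map vanishes first on $\cW\times\cW$, then on $\cW\times\cW'$ and $\cW'\times\cW$, and then identically. The mixed case is the same.
\end{proof}

Fix this $\cW$. Let $G_0\subset\mathrm{GL}(\cW)$ be the group preserving the varieties of almost all $s$ and almost all $M_y$. It contains $\exp A$ for every admissible $A$. We apply section \ref{sec:drift} with
\begin{equation}\label{eq:regime}
T_n\in G_0,\qquad L_n|T_n-1|\to0,\qquad L_n/R_n\to0,
\end{equation}
and $N_\theta=\{p:p(v)=0\}\oplus N_s$. Property (H1) is clear. For (H2), take small pieces on which $s$ is a smooth point of one variety and $v$ is a Lipschitz function of $s$. The bound for $N_s$ holds because $T_n$ preserves the variety. The other bound holds because $L_n|v-v'|\ll L_n|\tau|/R_n+L_n|T_n-1|$.

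Condition (R) extends to $\cV$-ergodic joinings. Indeed, such a joining near the diagonal is a mixture of graphs, with a law on $G$ that is invariant under conjugation by $\cW$. The matrix $\operatorname{Ad}(xgx^{-1})$ is polynomial in $x$, so it is constant by Poincar\'e recurrence. Then $xgx^{-1}g^{-1}$ is a homomorphism from $\cW$ to the centre, which contains no torus. By recurrence again it is trivial.

By lemma \ref{lem:tower}, the polynomials of proposition \ref{prop:drift} therefore have the form
\begin{equation}\label{eq:form}
\zeta(p,x)=\zeta_0(p)+Ax,\qquad A:\cW\to\cW\text{ admissible}.
\end{equation}
Replacing $T_n$ by $T_n\exp(-A/R_n)$ removes the second term. We call this the \emph{correction}.

Next choose $a_0\ne0$ with spectrum in a compact set on which $v$ is a function of $s$, and add $a_0$ to $\bm f$. For $a,a'$ with spectrum in this set, the expectation of $W(a)\overline{W(a')}$ in almost every $\cW$-ergodic component is $\langle a,a'\rangle$. To see this, cut $I$ into short intervals. Terms from different intervals have disjoint $\cW$-spectra. By lemma \ref{lem:product} the remaining terms tend in $L^1$ to $\sum_\Pi a\overline{a'}$, whose conditional expectation is constant because there are no invariant vectors.

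Let $\Delta_L(\omega,\omega')$ be the mean square distance of the fields $W(\bm f)$ on $B_L\subset\cU$. By \eqref{eq:proper} there is $c_0>0$, independent of $L$, such that almost every $\cW$-ergodic component $\PP_1$ satisfies
\begin{equation}\label{eq:noperiod}
\int\Delta_L(\omega,x\omega)^2\,d\PP_1\ge c_0^2\qquad(x\in\cW,\ |x|\ge1).
\end{equation}

\subsection{Persistence}

Given $L$, $\tau$ and a set $\Omega_1$, an \emph{$R$-chart} is a map $\phi(x)=(x_0+Tx)\omega$ on $\cW$, with $\omega\in\Omega_1$, $|x_0|\le10R$, $T\in G_0$ and $|T-1|\le\tau$. Let $d_R(\phi,\phi')$ be the root mean square of $\Delta_L(\phi(x),\phi'(x))$ on $B_R$. Let $\eta_1$ be a small constant, below the threshold of proposition \ref{prop:drift}.

\begin{lemma}\label{lem:persist}
For each $\eta>0$ there are $\eta',J,L,\tau,R_0$, a component $\PP_1$ satisfying \eqref{eq:noperiod}, and a set $\Omega_1$ with $\PP_1(\Omega_1)>0$, such that the following hold for $R$-charts with $R\ge R_0$.
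\begin{enumerate}
\item Among $J$ charts within $\eta_1$ of one chart, two are within $\eta'$.
\item If $d_R(\phi,\phi')\le\eta'$, there is an affine map $\psi$ with linear part in $G_0$, moving points of $B_R$ by at most $1$, such that $d_{R'}(\phi,\phi'\psi)\le\eta/2$ for all $R'\ge R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=L_n\to\infty$. Apply the ergodic theorem first for $\cU$ and then for $\cW$. We can choose $\PP_1,\Omega_1,\tau,R_0$ depending on $n$ so that all sequences of charts are generic and satisfy \eqref{eq:regime}. We show that the lemma holds for large $n$. The first part follows from proposition \ref{prop:drift}, since $\zeta$ ranges over a bounded set.

For the second part we would like to correct the charts at every dyadic scale. We must show that the small errors in $\zeta_0$ do not accumulate. We do so by following finitely many individual planes of $\bar Y$.

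The \emph{flat} of a plane $y\in\bar Y$ is $\{p:p(v)=0\}\oplus M_y$. Its Palm law is invariant under the flat and ergodic under the first summand. Use the mean ergodic theorem for that summand and the maximal inequality for $M_y$. For all but a proportion $o(1)$ of the planes in a compact set, the surroundings along the flat equidistribute with respect to $\nu_y$ at scale $(L_n,R')$, uniformly in $R'$. Call such planes \emph{good}. We choose $\PP_1$, $\Omega_1$ and $R_0$ so that this proportion is also $o(1)$ in our charts.

\emph{Claim.} Consider a corrected sequence, with limit $g_p=\exp\zeta_0(p)$. Let $y_n\to y$ and $y_n'\to y'$ be good planes of the two configurations at $\xi=(p_0,0)$, with the same limiting direction and bounded $w$. Suppose that the limits lie in a fixed compact set on which the almost everywhere statements above hold. Then $y'=g_{p_0}y$ and $w\to0$.

Take $a\in L^2(Y)$ supported away from the direction of $y$. By lemma \ref{lem:tower}, we can approximate it by a finite sum of spectral pieces on which restriction to the flat is bi-Lipschitz, in each of the two factors. For such a piece, the trace inequality for Fourier transforms of densities on a submanifold \cite[\S7.1]{Ho} bounds the mean square on the flat by a weighted mean square on $\cV$. Apply it, near each $p$, to the difference of the fields $W(a)(\omega)$ and $W(\pi(g_p)a)(\omega')$. The error of the approximation is small in probability on the flats, since the planes are good and lemma \ref{lem:product} bounds second moments under the Palm laws.

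It follows that, in the limit, the other planes of the two configurations are related by $g_p$ along the flat. Their laws at $(p,\eta)$ are $\nu_y$ and $\exp(w\eta)\nu_{y'}$. Letting $p\to p_0$ we get $\exp(w\eta)\nu_{y'}=g_{p_0}\nu_y$ for all $\eta\in M_y$. A point of $\bar Y$ is determined by its direction and its Palm law, so the claim follows.

Now suppose the second part fails along a sequence. Correct it at the initial scale, obtaining a small polynomial $\zeta_0^*$. Since $\fg$ acts faithfully on $\bar Y$, any other small $\zeta_0$ violates
\begin{equation}\label{eq:pin}
\exp\zeta_0(p)\,y=\exp\zeta_0^*(p)\,y
\end{equation}
on a set of $(p,y)$ of positive measure. By compactness, finitely many open conditions on points $(p_i,y_i)$ ensure that \eqref{eq:pin} at these points forces $\zeta_0$ to be as close to $\zeta_0^*$ as we wish.

By lemma \ref{lem:match}, most planes have a partner with $w\to0$. For most $x$ in the initial ball, the slice $B_{L_n}\times\{x\}$ is generic for $\cU$. So we may choose such an $x$, and on its slice finitely many pairs of good planes which satisfy the open conditions, have $w\to0$, and are related in the limit by $\exp\zeta_0^*$. Take $x$ as the new origin.

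Fix a small $\eta''$ in terms of $\eta$, and take $\eta'$ much smaller. Suppose that at some scale $R'$ the distance is at most $\eta''$ and the chosen pairs have $|w|\le1$. We assert that, for large $n$ and uniformly in $R'$, the same holds at scale $2R'$ after a correction. If not, apply proposition \ref{prop:drift} to a sequence of failures and correct it. The claim gives $w\to0$, and gives \eqref{eq:pin} at the chosen points. So the limiting distance at scale $2R'$ is less than $\eta''$, a contradiction.

The correction at scale $R'$ has size $\epsilon/R'$, where $\epsilon\to0$ with $\eta''$. The corrections therefore converge to the required $\psi$.
\end{proof}

\subsection{Proof of proposition \ref{prop:high}}

Apply lemma \ref{lem:persist} with $\eta$ much smaller than $c_0$ and $\eta_1$. Take $R_1$ large, and a subset $\Omega_2\subset\Omega_1$ of positive measure and $d_{R_1}$-diameter at most $\eta'$. Fix a $\PP_1$-typical $\omega\in\Omega_2$ and put $\phi(x)=x\omega$. Call $\gamma(x)=h+Tx$ a \emph{return from radius} $R$ if $d_{R'}(\phi,\phi\gamma)\le\eta$ for all $R'\ge R$.

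Each $h$ with $h\omega\in\Omega_2$ is within $1$ of the translation part of a return from radius $R_1$ with $|T-1|\le\tau':=2/R_1$. We call these returns \emph{basic}. By the ergodic theorem their translation parts are $o(R)$-dense in $B_R$. For large $\ell$, some basic return satisfies
\begin{equation}\label{eq:state}
\ell/2\le|h|\le2J\ell,\qquad R|T-1|\le\ell/4,\qquad|T-1|\le\tau'.
\end{equation}

Let $\gamma$ be any return from a radius $R$ satisfying \eqref{eq:state}, with $t=|T-1|>0$. Put $R'=2J\ell/t\ge8R$. Choose a unit vector $u$ with $|(T-1)u|=t$. For $i\le J$ choose a basic return $\gamma_i$ with translation part within $\ell/(100t)$ of $i\ell u/t$.

The commutator $\delta_i=\gamma\gamma_i\gamma^{-1}\gamma_i^{-1}$ satisfies $d_{R'}(\phi,\phi\delta_i)\ll\eta$. Its linear part is $1+O(\tau't)$, and its translation part is within $\ell/100+O(\tau'J\ell)$ of $i\ell(T-1)u/t$. By the two parts of lemma \ref{lem:persist}, some $\delta_i\psi\delta_j^{-1}$ with $i\ne j$ is a return from radius $R'$. Its linear part $T'$ has $R'|T'-1|\ll\tau'J\ell+1$. If $R_1$ and then $\ell$ were chosen large enough, this return again satisfies \eqref{eq:state}.

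We thus obtain returns satisfying \eqref{eq:state} with $R\to\infty$. (If $T=1$ at some stage, we simply increase $R$.) Along a subsequence $h\to h_\infty$ and $R(T-1)\to A$. The ergodic theorem shows that the average over $x\in B_1$ of $\int\Delta_L(\omega,(h_\infty+Ax)\omega)^2d\PP_1$ is at most $\eta^2$. Since $|h_\infty+Ax|\ge\ell/4$, this contradicts \eqref{eq:noperiod}. \qed

\section{Proof of the main theorems}\label{sec:main}

We return to $\cW=0$. By lemma \ref{lem:double} and proposition \ref{prop:high}, $\ft_j=0$ for $j\ge2$. For $A\in\ft_1$ the curve $Ap_u$ has order $2$. Put
\begin{equation}
F(u)=\{Ap_u:A\in\ft_1\},
\end{equation}
and let $k$ be the generic dimension of this space. It contains $p_u$, and it is abelian since $[\ft_1,\ft_1]\subset\ft_2$. If $Ap_u$ vanishes at two points, it is a scalar polynomial times an element of almost every $\fk_v$, so $A=0$. Hence $\dim\ft_1\le2k$, and proposition \ref{prop:upper} gives
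\begin{equation}\label{eq:2k}
\dim\bm\rho\le2k
\end{equation}
for every tuple of profiles on the model.

\subsection{Proof of theorem \ref{thm:rigid}}

The following contradicts \eqref{eq:2k}, and so proves the theorem.

\begin{proposition}
Some tuple of profiles on the model has $\dim\bm\rho\ge2k+1$.
\end{proposition}

\begin{proof}
We apply a product of random symmetries to the configuration. Each factor is visible on one interval of directions and nearly trivial on the next smaller one. We then recover all the factors from the pattern.

\emph{Test functions.} Let $\bm\rho$ consist of profiles smoothed by nonnegative functions in $C_c^\infty(G)$. For a fixed bump function $\chi$ put
\begin{equation}
\bm\rho_\epsilon=\epsilon^{1/2}\!\int\chi(\epsilon t)\,\bm\rho\circ S^t\,dt,\qquad |X|_{v,\epsilon}=\operatorname{dist}(X,\fk_v')+\epsilon\operatorname{dist}(X,\fk_v).
\end{equation}
Let $\|\cdot\|_v$ be the $L^2$ norm over the direction $v$. As $\epsilon\to0$, the rescaled function $\bm\rho_\epsilon$ tends to the product of a bump function with $\int\bm\rho\circ S^t\,dt$. Derivatives in $\fg/\fk_v'$ act on this integral. Derivatives in $\fk_v'$ act on the bump function and gain a factor $\epsilon$, and the two kinds are orthogonal in the limit.

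We may assume that the speeds of the shifts are bounded on the support of $\bm\rho$. Taking enough profiles, we find a set $A_0\subset I$ of positive measure such that, uniformly for $v\in A_0$ and small $\epsilon$,
\begin{equation}\label{eq:smooth}
\|\bm\rho_\epsilon\|_v\asymp1,\qquad\|X\bm\rho_\epsilon\|_v\asymp|X|_{v,\epsilon},\qquad\|X^2\bm\rho_\epsilon\|_v\ll|X|_{v,\epsilon}^2.
\end{equation}

\emph{Cells.} Fix a small $\kappa$ and then a large integer $H$. Put $d=\dim\fg$ and $\epsilon_j=H^{-j-1}$. We partition $A_0$ into cells of level $j$, each lying in one of $H^j$ equal subintervals of $I$. Given such a cell $A$, let $\|\cdot\|_\kappa$ be the norm on $\fg$ whose unit ball is the closed convex hull of
\[
\{X:\ |X|_{v,\epsilon_j}\le1\text{ outside a proportion }\kappa\text{ of }A\}.
\]
This set is bounded by proposition \ref{prop:minimal}. If $\|X\|_\kappa>1$, then $|X|_{v,\epsilon_j}>1$ on a proportion at least $\kappa$ of $A$. Using a basis of nearly maximal determinant, we find $A_\kappa\subset A$, of proportion at least $1-d\kappa$, on which $|X|_{v,\epsilon_j}\le2d\|X\|_\kappa$ for all $X$. The cells of level $j+1$ in $A$ are the intersections of $A_\kappa$ and $A\setminus A_\kappa$ with the $H$ smaller intervals.

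Take coordinates in which $\|\cdot\|_\kappa$ is comparable to the Euclidean norm. Take $k$ curves $Ap_u$ that generically span $F(u)$, and consider the $k\times k$ minor with the largest supremum on the interval. By the Remez inequality it is $\gg_\kappa$ this supremum outside at most $\kappa H$ \emph{exceptional} subintervals. For $v_0$ outside them, Cramer's rule writes each $X\in F(v_0)$ as $c(v_0)$, for a curve $c$ of order $2$ and bounded degree with $\|c\|_\kappa\ll_\kappa\|X\|_\kappa$ on the interval. Taylor's formula and \eqref{eq:order} give
\begin{equation}\label{eq:decay}
|X|_{v,\epsilon_{j+i}}\ll_\kappa H^{-2i}\|X\|_\kappa\qquad(v\in A_\kappa,\ |v-v_0|\le H^{-j-i}|I|).
\end{equation}
We choose the exceptional subintervals so that, in the same way, \eqref{eq:decay} holds with $H^{-3i}$ for $X=p_{v_0}$.

Choose $v_0$ uniformly in $A_0$, and let $A_j$ be its cell of level $j$. Call the level \emph{good} if $v_0$ lies in $(A_j)_\kappa$ and in no exceptional subinterval. The first condition fails with probability at most $d\kappa$. The probability that the second fails at $\alpha n$ of the first $n$ levels is $O(4^n\kappa^{\alpha n})$. So the expected proportion of good levels tends to one as $\kappa\to0$.

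\emph{Digits.} At a good level consider the box
\[
\mathcal B=\{X\in F(v_0):\|X\|_\kappa\le H^2\}+\{X\in\R p_{v_0}:\|X\|_\kappa\le H^3\}.
\]
We claim that for every $C$ there is $\delta>0$, independent of the cell, and a set $\mathcal D_j\subset\delta\mathcal B$ of cardinality $\asymp_{\kappa,C}H^{2k+1}$, such that distinct $X,X'\in\mathcal D_j$ satisfy
\begin{equation}\label{eq:separate}
\|1_{A_j}(\pi(\exp(X-X'))\bm\rho_{\epsilon_j}-\bm\rho_{\epsilon_j})\|\ge C\delta|A_j|^{1/2}.
\end{equation}
Put $\kappa'=\kappa/(2d)$, take $D$ large, and let $\delta=c/(DH^3)$ with $c$ small.

Suppose first that $\|\cdot\|_{\kappa'}\le D\|\cdot\|_\kappa$ on $F(v_0)$. Then all elements of $\delta\mathcal B$ have small seminorm on $A_{\kappa'}$, so \eqref{eq:smooth} lets us linearize there. Any subset that is separated by a large multiple of $\delta$ in $\|\cdot\|_\kappa$ will do.

Otherwise there is $X\in F(v_0)$ with $\|X\|_\kappa=\delta$ and $\|X\|_{\kappa'}>D\delta$. By \eqref{eq:smooth} and the Paley--Zygmund inequality, the spectral measure of $X$ at $1_{A_j}\bm\rho_{\epsilon_j}$ has mass $\gg_\kappa|A_j|$ at frequencies $\gg D\delta$. So the $t\in[-1,1]$ for which $tX$ violates \eqref{eq:separate} have measure $O_{\kappa,C}(1/D)$. For large $D$ we can choose enough multiples of $X$. This proves the claim. At other levels put $\mathcal D_j=\{0\}$.

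Given $v_0$, choose $g_j$ independently and uniformly in $\exp\mathcal D_j$ for $j<n$, and put $\omega'=g_0\cdots g_{n-1}\omega$. Then $\omega'$ has law $\PP$ and is independent of $v_0$ and the $g_j$. By \eqref{eq:smooth} and \eqref{eq:decay},
\begin{equation}\label{eq:earlier}
\|1_{A_j}(\bm\rho_{\epsilon_j}\circ g_0\cdots g_j-\bm\rho_{\epsilon_j}\circ g_j)\|\ll_\kappa\delta|A_j|^{1/2}.
\end{equation}
Take $C$ large in terms of $\kappa$. Then, among $g\in\exp\mathcal D_j$, the inner product
\begin{equation}\label{eq:score}
\langle\bm\rho_{\epsilon_j}\circ g_0\cdots g_j,\ 1_{A_j}\,\bm\rho_{\epsilon_j}\circ g\rangle
\end{equation}
is largest for $g=g_j$, by a margin of at least $\delta^2|A_j|$.

\emph{Decoding.} Put $R=(4H)^n$ and let $\eta$ be small. By Fubini's theorem and invariance, there is a code for $\omega'$ with $\cN(\bm\rho,R/\eta,\eta^3)+1$ values which gives its pattern on the constants $p\in[0,R]$, with resolution $\eta/R$ in direction. The error is $O(\eta)$, except with probability $O(\eta)$.

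Suppose we know $v_0$, $\omega$ and $g_{j+1},\dots,g_{n-1}$, and hence the planes of $g_{j+1}\cdots g_{n-1}\omega$. Moving the smoothing to the second factor writes \eqref{eq:score} as $\langle\bm\rho\circ g_0\cdots g_j,\bm h\rangle$, where $\bm h$ is bounded and known. We estimate it by
\begin{equation}\label{eq:estimate}
\frac1R\sum_y\int_0^R\bm\rho(g_0\cdots g_jS^ty)\cdot\bm h(S^ty)\,dt,
\end{equation}
summed over these planes. We read the first factor from the code at the direction $v(y)$, truncated to have bounded integral.

By lemma \ref{lem:product}, the sum \eqref{eq:estimate} has variance $O(|A_j|/R)$. Summed over the at most $(2H)^n$ cells, the standard deviations give $o(1)$. For the error in reading, give each plane the weight $\sup_{0\le t\le R}|\bm h(S^ty)|$. These weights are bounded, and their expected total over directions in an interval $I'$ is $O(R|I'|)$, whichever digits are used in each cell. The error of the code therefore contributes $O(\eta)$ in total. So do the pairs of planes with directions within $\eta/R$, again by lemma \ref{lem:product}.

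Thus we recover $g_j$ with a probability of error that tends to zero as $n\to\infty$ and $\eta\to0$, uniformly in $j$. The chain rule for information and Fano's inequality give
\[
\log\cN(\bm\rho,R/\eta,\eta^3)\ge n(1-o_\kappa(1))\big((2k+1)\log H-O_\kappa(1)\big).
\]
Divide by $\log R=n\log4H$. Let $H\to\infty$ and then $\kappa\to0$.
\end{proof}

\subsection{Proof of theorems \ref{thm:BT} and \ref{thm:other}}\label{sec:apps}

\begin{proof}[Proof of theorem \ref{thm:BT}]
Let $(Q,\epsilon)$ be random, with a smooth compactly supported density on positive definite forms times $(0,\infty)$. Put $E=\epsilon T$, and consider the points
\begin{equation}\label{eq:points}
(v,q)=\Big(\frac{m_2}{m_1},\ \frac{T(Q(\bm m)-E)}{m_1^2}\Big),\qquad m_1>0.
\end{equation}
Adding $T^{-1}m_1^2p(m_2/m_1)$ to $Q$ adds $p(v)$ to $q$, and changes the density by $o(1)$ in $L^1$. So every limit of this process is $\cU$-invariant, conditionally on $(Q,\epsilon)$. For bounded $(v,q)$ we have
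\[
t:=Q(\bm m)-E=\frac{\epsilon q}{Q(1,v)}+o(1).
\]

We compute two moments against smooth test functions. After integration over $E$, the first is a Riemann sum in $\bm m/\sqrt T$. It gives the conditional intensity
\begin{equation}\label{eq:intensity}
\frac{dv\,dt}{2Q(1,v)}.
\end{equation}
For $\bm m\ne\bm m'$, the linear function $Q\mapsto Q(\bm m)-Q(\bm m')$ has gradient $\asymp\sqrt T|\bm m-\bm m'|$. The pair therefore contributes $O(T^{-3/2}|\bm m-\bm m'|^{-1})$. Pairs with $|\bm m-\bm m'|\le\delta\sqrt T$ give $O(\delta)$ in total. After integration over $E$ and $Q$, the others form a Riemann sum in $(\bm m,\bm m')/\sqrt T$. So the conditional second factorial moment tends to the square of \eqref{eq:intensity}.

By lemma \ref{lem:components} and theorem \ref{thm:rigid}, every limit is conditionally Poisson with intensity \eqref{eq:intensity}, on each compact interval of directions. Large $|v|$ are negligible by the first moment, and $\int dv/(2Q(1,v))=\pi(4\alpha\gamma-\beta^2)^{-1/2}$. By approximation, the average over $Q$ of the law of $\{\lambda_j-t\}$, with $t$ uniform in $[0,T]$, converges to the Poisson law.

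For individual $Q$, these laws are asymptotically translation invariant. Any limit in distribution is thus a random translation invariant law whose mean is the Poisson law. The latter is ergodic, hence extreme, so the limit is almost surely Poisson. This is convergence in measure.

In particular the probability of an empty interval, which is $T^{-1}\sum_{\lambda_j\le T}(\lambda_{j+1}-\lambda_j-s)_++o(1)$, tends to $\e^{-s}$. These functions of $s$ are convex, so their derivatives converge. This gives \eqref{eq:gaps}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:other}]
It suffices to check invariance and two moments. The rest of the argument is unchanged.

For the first family, change variables so that $Q=|\bm x|^2$. Then $\bm x$ runs over a uniformly random translate of a lattice. Let $\varphi$ be its argument, and put $v=\tan(\varphi/2)$ and $q=(1+v^2)(|\bm x|^2-E)$. Moving $\bm x$ by $\bm\eta/\sqrt E$ and $E$ by $-c$ adds
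\[
(1+v^2)(c+2\eta_1\cos\varphi+2\eta_2\sin\varphi)+o(1)
\]
to $q$, and the main term is an arbitrary element of $\cU$. The first moment is exact. The second is a sum over nonzero lattice vectors $\bm k=\bm x'-\bm x$, with terms $O(T^{-1/2}|\bm k|^{-1})$. As before it is a Riemann sum, apart from $O(\delta)$, and tends to the Poisson value.

For the second family, let $P$ be a quadratic polynomial whose three coefficients are uniform modulo one. The points $(n/N,N(P(n)-j))$, with $n\le N$ and $j\in\Z$, form a $\cU$-invariant process. The values of $P$ at two distinct integers are independent and uniform modulo one, which gives both moments.
\end{proof}

\end{document}
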